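\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}

\begin{document}
\title[The random Majorana chain with weak interactions]
{The random Majorana chain with weak interactions and the infinite randomness fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral gap of a critical random transverse-field Ising chain of length $L$
is $\exp(-X_L\sqrt L)$, where $X_L$ converges in law to a Brownian functional.
Whether this behavior survives interactions that destroy the free fermion
structure has been disputed. We prove that it does, for every nondegenerate law
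of the couplings with compact support in $(0,\infty)$ and every sufficiently weak
finite range, time reversal invariant quartic interaction, of either sign. The
limit law is the free one up to a scale factor. The proof is a convergent
renormalization in which the remaining fermions sit near alternating extrema of
a potential. Its estimates are uniform in the couplings.
\end{abstract}
\maketitle

\section{Introduction}

For even $L$, let $\gamma_1,\dots,\gamma_L$ be self-adjoint operators on
$\mathbb C^{2^{L/2}}$ with $\gamma_x\gamma_y+\gamma_y\gamma_x=2\delta_{xy}$. Let
$(t_x)_{x\ge1}$ be i.i.d.\ with values in $[a,1]$, where $a>0$, and put
$\sigma_0^2=\operatorname{Var}(\log t_1)$. Fix a real linear combination $Q$ of
finitely many monomials $\gamma_{x_1}\gamma_{x_2}\gamma_{x_3}\gamma_{x_4}$ whose
indices are distinct and have an even sum. The last condition is time reversal
invariance, and the standard example is $Q=\gamma_1\gamma_2\gamma_3\gamma_4$. With
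$Q_x$ the translate of $Q$ by $x$, set
\[
H_L=\sum_{x=1}^{L-1}i\,t_x\gamma_x\gamma_{x+1}+g\sum_xQ_x ,
\]
the second sum running over the translates that fit in $[1,L]$. We write
$\Delta_L$ for the difference between the two lowest eigenvalues of $H_L$,
counted with multiplicity, and $B$ for a standard Brownian motion.

At $g=0$ this is the critical random transverse-field Ising chain, and the
following law of Fisher and Young \cite{FY} holds.

\begin{fact}\label{free}
If $g=0$, then $-L^{-1/2}\log\Delta_L$ converges in distribution to
$\sigma_0\max_{[0,1]}|B|$.
\end{fact}

Indeed, $\Delta_L$ is then twice the least singular value of a bidiagonal matrix.
Inverting that matrix shows that $-\log\Delta_L$ is, up to $O(\log L)$, the largest
rise of the random walk $\sum_{y<x}(-1)^y\log t_y$. The theorems of Donsker and
L\'evy do the rest.

The scale $\sqrt L$ is the signature of the infinite randomness fixed point,
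which D.~Fisher \cite{F} found by means of the decimation of Ma, Dasgupta and Hu
\cite{MDH}. Its stability for $g\ne0$ has been controversial. Simulations by
Milsted et al.\ \cite{Mi} showed localization for repulsive interactions. Karcher,
Sonner and Mirlin \cite{KSM} argued that the interaction is a relevant
perturbation of the Majorana chain, although it is irrelevant for complex
fermions. Chepiga and Laflorencie \cite{CL} describe the problem as largely open,
and their simulations favor stability. Rigorous results on weak interactions are
available when the free system has a gap \cite{Ha,DS}, and at criticality for
Ising models with constant \cite{GGM} or weakly quasi-periodic \cite{GM}
couplings, whose exponents are those of the pure model. We know of no earlier
proof for the problem above.

The results are stated next. Section~\ref{prelim} introduces the objects on which
the renormalization acts. In Section~\ref{main} we formulate its properties and
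deduce the results from them. The longer proofs are collected in
Section~\ref{lemmata}.

\subsection{The gap of the interacting chain}

\begin{theorem}
There are $g_0,C_0>0$, depending only on $a$ and $Q$, with the following property.
For every real $g$ with $|g|\le g_0$ there is $\sigma(g)\ge0$ such that
$|\sigma(g)-\sigma_0|\le C_0|g|$ and
\[
-\frac{\log\Delta_L}{\sqrt L}\ \Longrightarrow\ \sigma(g)\max_{0\le s\le1}|B_s|
\]
as $L\to\infty$ through even values.
\end{theorem}

The classical formula for the law of $\max|B|$ gives at once the following.

\begin{corollary}\label{law}
If $|g|<\min(g_0,\sigma_0/C_0)$, then $\sigma(g)>0$, and for $u>0$
\[
\PP\big(\Delta_L\ge e^{-u\sqrt L}\big)\to
\frac4\pi\sum_{n\ge0}\frac{(-1)^n}{2n+1}
\exp\Big(-\frac{(2n+1)^2\pi^2\sigma(g)^2}{8u^2}\Big).
\]
\end{corollary}

\begin{corollary}\label{spin}
Let all $h_j,J_j$ be independent with the law of $t_1$. The Theorem and
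Corollary~\ref{law} hold, with $L=2n$, for the open chain of $n$ spins
\[
-\sum_jh_j\sigma^z_j-\sum_jJ_j\sigma^x_j\sigma^x_{j+1}
-g\sum_j\big(\sigma^z_j\sigma^z_{j+1}+\sigma^x_j\sigma^x_{j+2}\big).
\]
\end{corollary}

\subsection{The gap and the potential}

The disorder may be arbitrarily weak, but the range of $g$ for which we obtain
$\sigma(g)>0$ shrinks with $\sigma_0$. We make no claim about strong interactions or
about averaged correlation exponents.

We show that the gap is still governed by the largest rise of a potential, built
now from renormalized couplings. As in the treatment of diffusion in a Brownian
environment by Cheliotis \cite{Ch}, which rests on \cite{NP}, the decimation is
encoded by nested sequences of alternating extrema. Exact extrema are not suitable
here. The potential has long flat stretches and long monotone stretches, and an
expansion in $g$ has to converge in these too. Flat stretches are handled by
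weighting an extremum with the mass around it. In monotone stretches we retain
extra pairs of fermions.

\section{Preliminaries}\label{prelim}

We use parameters $\La$ (large), $\delta_0$ and $\delta$ (small), $K$ and $\rho$
(large), chosen in this order, each in terms of the earlier ones. Constants $C,c$
are absolute, $C_\La$ may depend on $\La$, and $C_\delta,c_\delta$ on
$\La,\delta_0,\delta$. In Section~\ref{main} and in the proofs of
Lemmata~\ref{gap} and~\ref{local}, $C$ and $c$ may depend on all parameters and on
$a,Q$. We write $x\equiv y$ when $x-y$ is even.

\subsection{Chains}

A \textbf{chain} on the sites $1,\dots,N$, with $N$ even, is a tridiagonal matrix
\[
D_{xx}(\om)=\om z_xe^{p_x(\om)},\qquad
D_{x,x+1}(\om)=-D_{x+1,x}(\om)=t_x(\om):=t_xe^{-b_x\om^2+q_x(\om)} .
\]
Here $p_x,q_x$ are even, analytic for $|\om|\le\delta_0$ and real for real $\om$,
with $|p_x(\om)|\le|\om|^{3/2}$ and $|q_x(\om)|\le|\om|^3$. Some disjoint pairs of
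adjacent sites are marked as \textbf{spacers}, and the other sites are
\textbf{active}. A bond leading out of a spacer is a \textbf{flank}.

\begin{definition}
A chain is \textbf{regular} if the following hold, with $c_0,c_1$ small absolute
constants and $\epsilon_0=c_0/1000$.
\begin{enumerate}
\item[(R1)] $0<t_x\le1$, $0<z_x\le2$, $-\epsilon_0\le b_x\le\La^{7/4}$, and
$z_x\ge1/2$ at active sites.
\item[(R2)] $b_xt_x^2\le(1-c_0)z_xz_{x+1}$ if $x$ and $x+1$ are active.
\item[(R3)] The bond of a spacer has $t_x\ge c_1$ and $|b_x|\le\epsilon_0$. A flank
has $t_x\le\exp(-\La^{1/4})$ and $b_x\ge1$.
\end{enumerate}
\end{definition}

Choose $f_x>0$ with $t_xf_xf_{x+1}=1$, and call $w_x=f_x^2$ the weight of $x$. On
either sublattice $f$ solves $D(0)f=0$ away from the ends. We have
$w_xw_{x+1}\ge1$ and
\begin{equation}\label{ff}
f_xf_y\le\prod_{x\le u<y}t_u^{-1}\qquad(x<y,\ x\not\equiv y).
\end{equation}
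To \emph{pad} the restriction of $D(\om)$ to $[x,y]$ means to add $1$ to its first
and to its last diagonal entry. Let $P_\om(x,y)$ be the determinant of the padded
restriction divided by $\prod_{x\le u<y}t_u(\om)$.

\begin{lemma}\label{decay}
Let $D$ be regular and $\delta/(4\La^2)\le\om\le\delta$.
\begin{enumerate}
\item[(i)] $|D(\om)^{-1}_{xy}|\le C_\delta/P_\om(x,y)$ for $x\le y$, and
$D(\om)^{-1}_{xx}\ge1/C_\delta$ for active $x$.
\item[(ii)] $P_\om\ge1$. Up to factors $C_\delta$, $P_\om(x,x+1)=1/t_x$ and
$P_\om(x,u)P_\om(u,y)=P_\om(x,y)$.
\item[(iii)] If $2\om\le\om'\le\delta$, then
$P_{\om'}(x,y)\ge C_\delta^{-1}e^{3c_\delta(y-x)}P_\om(x,y)$.
\end{enumerate}
\end{lemma}

\subsection{Skeletons}

Add ghost sites $0$ and $N+1$, which carry no field and whose weights are taken
arbitrarily large. For an interval $J$, let $m_x(J)$ be the sum of $w_y$ over
$y\in J$ with $y\equiv x$. Consider \textbf{nodes} $0=x_0<x_1<\dots<x_{r+1}=N+1$ of
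alternating parity. The open intervals between consecutive nodes are
\textbf{segments}. The \textbf{range} of a node consists of the node and the sites
of its parity in the two adjacent segments. Every site $x$ is in the range of
exactly one node, denoted $n(x)$. For $y$ in a segment $(i,j)$ put
\[
u(y)=m_i((y,j)),\qquad v(y)=m_j((i,y]).
\]

\begin{definition}
Let $\bar m_j$ be the total weight of the range of $j$. The nodes form a
\textbf{skeleton} if, with $\kappa$ a large absolute constant,
\begin{enumerate}
\item[(S1)] $u(y)v(y)\le\kappa\La^2$ in every segment;
\item[(S2)] $\bar m_i\bar m_j\ge100\La^2$ for consecutive nodes other than ghosts;
\item[(S3)] $w_j\ge\bar m_j/(\kappa\La)$, and the parts of the range of $j$ in
$(-\infty,j]$ and in $[j,\infty)$ both weigh at least $\bar m_j/\kappa$.
\end{enumerate}
\end{definition}

Condition (S1) is Muckenhoupt's criterion \cite{Mu} for the segment to have a gap
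of order at least $1/\La$.

\begin{lemma}\label{skeleton}
Every regular chain has a skeleton.
\end{lemma}

\begin{proof}
Let $\Theta=100\La$. Partition $[0,N+1]$ into consecutive intervals
$I_0,\dots,I_{r+1}$ with $r$ even, and let $m_n$ be the weight of the sites
$y\in I_n$ with $y\equiv n$. Choose $r$ and the partition to maximize
$\prod_n(m_n/\Theta)$. Merging three intervals does not increase the product, so
\begin{equation}\label{o1}
m_nm_{n+1}\ge\Theta^2\qquad\text{if }r>0.
\end{equation}
Take $x\in I_n$ and $x'\in I_{n+1}$ of parities $n$ and $n+1$. Suppose that a
fraction $\lambda$ of $m_n$ lies at or to the left of $x$, and a fraction $\lambda'$ of
$m_{n+1}$ at or to the right of $x'$. Inserting the two intervals $(x,y]$ and
$(y,x')$, or moving the cut to just before $x'$, gives respectively
\begin{equation}\label{o2}
m_{x'}((x,y])\,m_x((y,x'))\le\frac{\Theta^2}{\lambda\lambda'},\qquad
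m_x\big(I_{n+1}\cap(x,x')\big)\le\frac{m_n}{\lambda'} .
\end{equation}
The mirror image of the second inequality holds too.

The \emph{core} of $I_n$ is the set of its sites of parity $n$ that have at least
$m_n/3$ on each closed side. It weighs at least $m_n/3$. For any choice of one
node in each core, \eqref{o1} and \eqref{o2} give (S1), (S2),
$m_n\le\bar m_{x_n}\le7m_n$ and the second half of (S3). Choose the heaviest site of
each core, of weight $w$, say. If the core has $k$ sites, then $kw\ge m_n/3$. The
sites of the other parity between them weigh at least $(k-1)/w$. Applying
\eqref{o2} with $x'$ the last and $y$ the first site of the core, we get
$(k-1)m_n/(3w)\le9\Theta^2$. Hence $w\ge m_n/(13\Theta)$.
\end{proof}

We call this skeleton \textbf{standard}. In a block of $2k$ consecutive sites the
weights of the two parities have product at least $k^2$, by Cauchy--Schwarz. So
(S1) implies that
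\begin{equation}\label{double}
\text{inside a segment, $v$ at least doubles and $u$ at least halves every $C\La$ sites.}
\end{equation}

Long segments will now be subdivided. Every window of $C\La$ sites in a segment
$(i,j)$ contains a site $x\equiv j$ with
\begin{equation}\label{goodpair}
v(x)\le C'\La w_x,\qquad u(x)\le C'\La w_{x+1}.
\end{equation}
Indeed, by \eqref{double} the first inequality holds somewhere in the first half
of the window, and the second at some $x'\equiv j$ in the second half. Let $x\le x'$
be the last site of this parity where the first holds. If $x<x'$, then
$u(x+2)\le\kappa\La^2/v(x+2)\le\kappa\La w_{x+1}/C'$, and the second holds at $x$ as well.

Define the \emph{load} of a segment $(i,j)$ as
$\sum_{i\le x<j}(1+b_x^+)+\Sigma_{ij}$, where
\[
\Sigma_{ij}=\sum_{i<x<y<j,\ x\equiv j,\ y\equiv i}z_xz_yw_xw_y .
\]
Insert pairs $(x,x+1)$ satisfying \eqref{goodpair} as additional nodes, so that,
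with $C_2$ a large absolute constant,
\begin{enumerate}
\item[(S4)] the segments on the two sides of an inserted pair have at least
$\La^{3/2}$ sites and load at least $C_2\La^2$, and every segment has at most
$C\La^2$ sites and load at most $C\La^{7/2}$.
\end{enumerate}
This can be done greedily, starting anywhere. The reason is that the load is at
least the length and, by (S1), is additive up to $C\La^2$. Thus a shortest interval
that meets the two lower bounds meets the two upper bounds.

Segments and ranges now refer to the enlarged set of nodes. For a skeleton node
$j$, let $M_j$ be the sum of $z_xw_x$ over its range. For an inserted pair choose
\[
2v(x)\le M_x\le C\La w_x,\quad 2u(x)\le M_{x+1}\le C\La w_{x+1},\quad
M_xM_{x+1}=4\kappa\La^2,
\]
with $u,v$ as in \eqref{goodpair}. An error of one percent is tolerated in these
relations and in (S4), except when the skeleton is standard. Put
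\[
N_j=M_j/w_j,\qquad a_x=f_x/\sqrt{M_{n(x)}},
\]
with $a_x=0$ if $n(x)$ is a ghost. Let $D_S$ be the Schur complement of $D$ onto
the nodes other than ghosts, and define
\[
D'(\om)_{ij}=\La\,(N_iN_j)^{-1/2}D_S(\om/\La)_{ij}.
\]
The spacers of $D'$ are the inserted pairs.

\begin{lemma}\label{decimate}
If $D$ is regular, so is $D'$, with a fixed relative margin in the defining
inequalities. For consecutive nodes $t'=\La(M_iM_j)^{-1/2}$. Moreover
\[
z'_j=\sum_{n(x)=j}z_xa_x^2,\qquad \sum_{n(x)=j}a_x^2\le Cz_j'+C/\La,\qquad
c\le N_j\le C\La .
\]
Every active site of $D'$ is an active site of $D$.
\end{lemma}

\subsection{Grassmann integrals}

Make $[1,N]$ a metric space by giving the bond $[x,x+1]$ the length $1-\log t_x$.
Call this metric $d$. Put $\om_0=\delta/(4\La)$, and join every two sites $x<y$ by
a \emph{shortcut} of length
\[
K+\max_{x\le x'<y'\le y}\log P_{\om_0}(x',y').
\]
Let $\bar d\le d$ be the resulting path metric. The distance between space-time
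points is $\bar d(x,y)+|s-s'|^{1/2}$, and $T(\xi_1,\dots,\xi_n)$ is the least length
of a tree containing the $\xi_i$, extra vertices being allowed.

An \emph{interaction} is a series
$\V=\sum_n\int\psi(\xi_1)\cdots\psi(\xi_n)\,V_n(d\xi)$ in Grassmann fields
$\psi_x(s)$, even and invariant under time translations. Its norm is
\[
\|\V\|_\rho=\sum_{n\ge2}\rho^n\max_i\sup_{\xi_i}\int e^{T(\xi)}|V_n|(d\xi),
\]
the integral being over all variables except $\xi_i$. The $\xi_i$ are called legs.
All our expressions will be invariant under $\psi_x(s)\mapsto i(-1)^x\psi_x(-s)$,
and under complex conjugation combined with $\psi_x\mapsto(-1)^x\psi_x$, since the
action of $H_L$ is. So a quadratic kernel is odd in time between sites of equal
parity and even otherwise, and the corrections to $t,z,b$ below are real.

We use the bound of Salmhofer and Wieczerkowski \cite[Theorem 1]{SW}, with the
Gram constant replaced by a determinant bound as in \cite{PS}.

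\begin{fact}\label{SW}
Let the covariance $\Gamma$ have determinant bound $\alpha$, and let
$\sup_\xi\int|\Gamma(\xi,\xi')|e^{T(\xi,\xi')}d\xi'\le\alpha'$. If $\rho\ge C\alpha$
and $\alpha'\|\V\|_\rho\le c\alpha^2$, then $\log(\mu_\Gamma*e^{\V})$ is analytic in $\V$ and
\[
\|\log(\mu_\Gamma*e^{\V})-\V\|_{\rho/2}\le
C\big(\alpha/\rho+\alpha'\alpha^{-2}\|\V\|_\rho\big)\|\V\|_\rho .
\]
\end{fact}

The reference has no weights. Its proof is an expansion over trees of covariances,
and $T$ is subadditive along such trees, so the weights pass through it. A Majorana
field is covered by writing it as $\zeta+\bar\zeta$, with covariance $\Gamma/2$
between $\zeta$ and $\bar\zeta$. Determinant bounds add under sums. One is available
whenever the operator norm of $\hat\Gamma(\om)$ is integrable, by Gram's inequality,
and also for $(i\om+1)^{-1}$ times the identity \cite{PS}.

Fix an even cutoff $\chi$ of Gevrey class $3/2$, equal to $1$ on $[-\frac12,\frac12]$
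and supported in $[-1,1]$.

\begin{definition}
A \textbf{state} consists of a regular chain $D$, an analytic matrix $E(\om)$ of
bounded band width, and an interaction $\V$. It stands for $e^{\V}d\mu$, where the
Gaussian measure $\mu$ has covariance
\[
-i\delta\chi(\nu)\big(D(\delta\nu)+(1-\chi(\nu))E(\delta\nu)\big)^{-1}
\]
at frequency $\nu$. Its \textbf{size} is the larger of $\|\V\|_\rho$ and
$\sup_{x,y,|\om|\le\delta_0}|E_{xy}(\om)|e^{d(x,y)}$.
\end{definition}

The fields of a state are band limited, so $\psi=k*\psi$ for a fixed smooth $k$
with finite weighted norm. Taylor's formula can therefore be applied to $k$. The
remainder of order $p$ in the expansion of $\psi_x(s')$ about $s$ is an integral of
undifferentiated fields, of norm $O(|s-s'|^p)$ when $|s-s'|\le1$.

\begin{remark}
We write all formulas at zero temperature. At inverse temperature $\beta<\infty$ a
band limited field has finitely many modes, and the operations on states below
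are identities in a finite dimensional algebra. The kernels are lifted to the
time axis along their trees, and only the determinants contain antiperiodized
covariances. For fixed $L$ there are finitely many steps, and each converges as
$\beta\to\infty$ by dominated convergence. So we compute the limits of the Gibbs
correlation functions.
\end{remark}

\section{Proof of the Theorem and the Corollaries}\label{main}

The main estimate concerns one step of the renormalization.

\begin{lemma}\label{step}
Take a state of sufficiently small size $\eta$, and nodes chosen as above from any
skeleton. Integrate out the frequencies $1-\chi(\La\nu)$ and the sites that are not
nodes, and put $\psi_j(s)=N_j^{-1/2}\psi'_j(s/\La)$. After a linear substitution for
the fields at the new spacers, the result is a state of size at most $\eta/2$. Its
chain differs from $D'$ by factors $1+O(\eta)$ in $t$ and $z$, and by $O(\eta)$ in $b$.
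\end{lemma}

To start the iteration, multiply $H_L$ by a constant so that its free action is
$\frac12\int\psi(\partial_s+iA)\psi$, with $A_{x,x+1}=-A_{x+1,x}=t_x\le\om_0$. This
changes $\log\Delta_L$ and the alternating sums of $\log t_x$ by $O(1)$. The chain
$\om+A$ is regular, with all sites active.

Integrate out the covariance $-i(1-\chi(\om/\delta))(\om+A)^{-1}$. It differs from
$-i\om/(\om^2+1)$, the odd part of $(i\om+1)^{-1}$, by a term of integrable operator
norm. So it has a determinant bound. Since
$e^{\bar d(x,y)}\le C\prod_{x\le u<y}(3\om_0/t_u)$, the Neumann series in $A/\om$ gives
the decay required in Fact~\ref{SW}. Measuring time in units of $1/\delta$, we
obtain a state of size at most $C|g|$.

Iterating Lemma~\ref{step} gives a \textbf{run}: states at levels $k=0,1,\dots$,
on sets of sites $[1,L]=X_0\supset X_1\supset\cdots$, of sizes at most
$\eta_k=C|g|2^{-k}$. The run is standard if all its skeletons are.

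Whenever Lemma~\ref{step} multiplies the coupling between consecutive nodes $i<j$
by a factor, multiply the original coupling between $i$ and $i+1$ by the same
factor. Let $\hat t_x$ be the couplings obtained at the end, and define the
\textbf{renormalized potential}
\begin{equation}\label{U}
U_x=\sum_{y<x}(-1)^y\log\hat t_y .
\end{equation}
Note that $|\log(\hat t_x/t_x)|\le C|g|$. Let $R=\max_{x\le y}(U_y-U_x)$, and let
$\mathfrak n(h)$ be the largest number of disjoint intervals on each of which $U$
oscillates by at least $h$. The next two lemmata hold for every realization of
the couplings.

\begin{lemma}\label{gap}
If $C\log L\le h\le L$, then
$|\log\Delta_L+R|\le C\big(h+(\mathfrak n(h)+1)\log L\big)$.
\end{lemma}

\begin{lemma}\label{local}
There is a measurable function $\Phi$ on finite sequences of odd length such that,
for every $L$, every standard run and all $1\le x<y\le L$ with $x\not\equiv y$,
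\[
\big|U_y-U_x-(-1)^x\Phi(t_x,\dots,t_{y-1})\big|\le C|g| .
\]
\end{lemma}

\begin{proof}[Proof of the Theorem]
Use a standard run. Put $Z_y=\sum_{u<y}(-1)^u\log(\hat t_u/t_u)$ and
\[
\Psi([x,y])=\Phi(t_x,\dots,t_{y-1})-\sum_{x\le u<y}(-1)^{u-x}\log t_u .
\]
By Lemma~\ref{local}, $Z_y-Z_x=(-1)^x\Psi([x,y])+O(g)$, and the increments of $Z$
are $O(g)$. This has two consequences. First, $\Psi$ is additive up to $O(g)$ on
adjacent intervals with an even number of sites. Second,
$\Psi([1,n])+\Psi([2,n+1])=O(g)$ for even $n$. These two terms have the same law,
so $\EE\Psi=O(g)$ uniformly in the length.

Let $\bar\Psi=\Psi-\EE\Psi$. For a dyadic interval $I=(j2^p,(j+1)2^p]$ with halves
$I',I''$, put $\xi_I=\bar\Psi(I)-\bar\Psi(I')-\bar\Psi(I'')$ if $p\ge2$, and
$\xi_I=\bar\Psi(I)$ if $p=1$. For each $p$ these variables are i.i.d., centered and
bounded by $C|g|$. The binary expansion of $y$ gives
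\[
U_y=\sum_{u<y}(-1)^u\log t_u-\sum_{p\ge1}\ \sum_{I\subset[1,y],\,|I|=2^p}\xi_I+O(\log L).
\]
By Doob's inequality, the maximum over $y\le L$ of the $p$-th inner sum has $L^2$
norm at most $C|g|2^{-p/2}\sqrt L$. If only the terms $p\le P$ are kept, we have, up
to a bounded error, a centered random walk with i.i.d.\ bounded increments over
blocks of length $2^P$. Let $\sigma_P^2$ be its variance per site. The same $L^2$
bound gives $|\sigma_P-\sigma_{P-1}|\le C|g|2^{-P/2}$. Hence $\sigma_P$ converges to a
number $\sigma(g)$ with $|\sigma(g)-\sigma_0|\le C_0|g|$. By Donsker's theorem,
$L^{-1/2}U_{\lfloor L\,\cdot\rfloor}$ converges in law to $\sigma(g)B$ in the uniform
topology.

It follows that $R/\sqrt L$ converges in law to $\sigma(g)\max_{s\le s'}(B_{s'}-B_s)$,
which by L\'evy's theorem has the law of $\sigma(g)\max|B|$. It also follows that
$\mathfrak n(\epsilon\sqrt L)$ is tight for each $\epsilon>0$. Apply Lemma~\ref{gap}
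with $h=\epsilon\sqrt L$, and let $L\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spin}]
Put $\gamma_{2j-1}=\sigma^x_j\prod_{l<j}\sigma^z_l$ and
$\gamma_{2j}=\sigma^y_j\prod_{l<j}\sigma^z_l$. Then $i\gamma_{2j-1}\gamma_{2j}=-\sigma^z_j$
and $i\gamma_{2j}\gamma_{2j+1}=-\sigma^x_j\sigma^x_{j+1}$. So the spin Hamiltonian is
$H_{2n}$ with $Q=\gamma_1\gamma_2\gamma_3\gamma_4$.
\end{proof}

\section{Proofs of the lemmata}\label{lemmata}

\begin{proof}[Proof of Lemma~\ref{decay}]
If $D(\om)\phi=\zeta$ with real vectors, then
$\sum_xD_{xx}\phi_x^2=\langle\phi,\zeta\rangle$. So the active part of $\phi$ has squared
norm at most $C\|\phi\|\|\zeta\|/\om$. The equation at one site of a spacer determines
$\phi$ at the other. By (R3), the remaining part of $\phi$ therefore has norm at most
$C\|\zeta\|+\|\phi\|/2$. Hence $\|D(\om)^{-1}\|\le C/\om$. The same argument applies to
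every padded restriction, and to every restriction that does not split a spacer.

Consequently, cutting one bond of a padded restriction and padding the two new
ends changes the determinant by a factor at most $C_\delta$. This gives the second
sentence of (ii).

The determinant is a monomer-dimer partition function, with the diagonal entries
as monomer weights and $t_u(\om)^2$ as dimer weights. Consider the two
configurations that use every other bond. The product of their weights is at least
$\prod t_u(\om)^2$, so $P_\om\ge1$.

Let $\tilde D$ be the Schur complement of $D$ onto $[x,y]$. It is the restriction
plus nonnegative terms at the two ends, and
$|D^{-1}_{xy}|=\prod t_u(\om)/\det\tilde D$. Since $\tilde D^{-1}$ is bounded, padding
multiplies $\det\tilde D$ by at most $C_\delta$. This proves the first half of (i). If
$x=y$ is active, then $\tilde D\le C_\delta$, which proves the second half.

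For (iii) we may assume by (ii) that no spacer contained in $[x,y]$ contains $x$
or $y$. Eliminate these spacers by a Schur complement, which leaves $P$ unchanged.
Two sites separated by $m\ge1$ spacers become joined by one bond. The diagonal
term transmitted through a flank $t_0$ and a spacer $(1,2)$ obeys
\[
S=\frac{t_0^2\,(D_{22}+S')}{t_1^2+D_{11}(D_{22}+S')},
\]
where $S'$ is the term arriving from the other side. By (R3) and induction,
$|S|\le\exp(-\La^{1/4})|\om|$ for $|\om|\le\delta_0$. The new bond is the product of
the old ones divided by these denominators. It therefore has
$t\le\exp(-m\La^{1/4}/2)$ and $m/2\le b\le\La^2m$, with remainder $q=o(m\om^2)$.

In the reduced chain, let $\mu_u$ be the probability that $u$ is a monomer and
$\pi_u$ the probability that $(u,u+1)$ is a dimer. Up to a bounded contribution of
the two ends,
\[
\frac1\om\frac{\partial}{\partial\om}\log P_\om
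=(1+o(1))\sum_u\frac{\mu_u}{\om^2}+\sum_u2b_u(1-2\pi_u)+o(y-x),
\]
uniformly as $\delta\to0$. The first sum is over unpadded sites.

Put $k_u=z_uz_{u+1}/t_u^2\ge1/4$. Replacing a dimer by two monomers shows that
$\mu_u$ and $\mu_{u+1}$ are at least $(1-o(1))\om^2k_u\pi_u$. As
$\mu_u+\pi_{u-1}+\pi_u=1$, we get $\mu_u\ge\om^2/13$. Bonds with $\pi_u>1/2$ are
disjoint. By (R2), the negative term of such a bond is paid for by a fraction
$1-c_0/2$ of the two adjacent monomer terms. Every other bond contributes at least
$-2\epsilon_0$. This leaves at least $c$ per site of the reduced chain.

A bond with $m\ge1$ spacers contributes at least $cm$ in addition. If $\pi_u\le1/4$,
this comes from $b_u\ge m/2$. Otherwise the bond has an unpadded end, whose monomer
term exceeds $100\La^2m$. Integration from $\om$ to $\om'$ proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{decimate}]
By \eqref{double} and (S4), inserting pairs removes a negligible part of each
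$\bar m_j$. Write $\bar m_j=M_j$ for inserted nodes. Then $\bar m_j\le C\La w_j$ and
$\bar m_i\bar m_j\ge\La^2$ for all consecutive nodes. Across a new flank,
\eqref{double} gives $\bar m_i\bar m_j\ge\exp(c\sqrt\La)$.

Let $x$ be the left site of an old spacer. Then $w_{x+2}\ge c\exp(2\La^{1/4})w_x$. If
$x+2$ is not in the range of $j=n(x)$, then $x+1$ is the next node, and
$w_x\le C/w_{x+1}\le C\bar m_j/\La$. Right sites of spacers behave symmetrically. So
in each range, and in each closed half of it, old spacers weigh at most
$C\bar m_j/\La$. This gives $\bar m_j/3\le M_j\le2\bar m_j$ and the inequalities
displayed in the lemma. It also shows that for a skeleton node each closed half of
the range contributes at least $cM_j$ to $M_j$.

If $x$ were a skeleton node, (S3) would force $x+1$ to be the next one. Then (S1),
applied across the two flanks, would give $\bar m_x\bar m_{x+1}\le Cw_xw_{x+1}\le C$,
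contrary to (S2). This proves the last assertion.

In a segment $(i,j)$, call the bond $(x,x+1)$ \emph{matched} if $x\equiv j$. By (S1),
matched bonds have $t_x\ge c/\La$, so they are not flanks. The monomer-dimer
expansion gives
\[
\det D_{(i,j)}(\om)=\big(1+\Sigma_{ij}\om^2+O(C_\La|\om|^{7/2})\big)\prod_{\rm matched}t_x(\om)^2 .
\]
The coupling in $D_S$ is $\prod_{i\le x<j}t_x(\om)$ divided by this determinant.
Similarly,
\[
(D_S)_{jj}=\sum_{n(x)=j}D_{xx}(\om)\frac{w_x}{w_j}\,\big(1+O(C_\La|\om|^2)\big).
\]
These identities give the formulas for $t'$ and $z'$, and with them all the
conditions on $t'$ and $z'$. They also give
\[
|p'|\le2|\om/\La|^{3/2}+C_\La|\om|^2,\qquad
|q'|\le C\La^2|\om/\La|^3+C_\La|\om|^{7/2},
\]
which suffices for small $\delta_0$, and
\[
\La^2b'=\Sigma_{ij}-\sum_{\rm matched}b_x+\sum_{\rm unmatched}b_x .
\]

For a matched bond between active sites, $\Sigma_{ij}$ contains the term
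$z_xz_{x+1}/t_x^2$, and (R2) applies. A matched spacer is followed by an unmatched
flank, which has $b\ge1$. Therefore
$c\cdot\text{load}-C\le\La^2b'\le2\cdot\text{load}$. With (S4), this gives the bounds
on $b'$ in (R1) and for flanks. For a new spacer, $|b'|\le\La^{-1/4}$.

Finally let $i,j$ be skeleton nodes. The outer halves of their ranges do not enter
$\Sigma_{ij}$, so $\Sigma_{ij}\le(1-c)M_iM_j$, with $c$ depending only on $\kappa$. Since
$|b_x|\le\min(\La^{7/4},Ct_x^{-2})\le C\La^{7/8}f_xf_{x+1}$, Cauchy--Schwarz gives
\[
\sum_{i\le x<j}|b_x|\le C\La^{7/8}(M_iM_j)^{1/2}\le C\La^{-1/8}M_iM_j .
\]
This proves (R2), with a margin, for $c_0$ small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
\emph{Step 1: integration.} Let $Y$ be the set of sites that are not nodes, and let
$h(\om)$ extend a vector on the nodes so that $D(\om)h(\om)=0$ on $Y$. Then
\[
D^{-1}=D_Y^{-1}+h(\om)D_S^{-1}h(-\om)^T .
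\]
The entry $h_{xj}(0)$ is $f_x/f_j$ if $j=n(x)$ and $0$ otherwise. Cramer's rule in a
single segment gives
\[
|(D_Y^{-1})_{xy}|\le C_\La e^{-d(x,y)},\qquad
|h_{xj}(\om)-h_{xj}(0)|\le C_\La|\om|e^{-d(x,j)} .
\]

Let $\Gamma$ be the covariance of the state minus the part
$-i\delta\chi(\La\nu)hD_S^{-1}h^T$, which is kept. It is the sum of
$-i\delta\chi(\La\nu)D_Y^{-1}$ and a term supported where $2\om_0\le|\delta\nu|\le\delta$.
At these frequencies, Lemma~\ref{decay} bounds $D^{-1}$ in the Banach algebra of
matrices that are summable with weight $\exp(\bar d(x,y)+c_\delta|x-y|)$. The matrix
$E$ is a small perturbation in this algebra. Hence $\hat\Gamma$ is a Gevrey function
with values in the algebra, and $\Gamma$ decays in time like
$\exp(-c_\delta'|s|^{2/3})$. Fact~\ref{SW} applies. For $\rho$ large and $\eta$ small,
integrating out $\Gamma$ changes $\V$ by an arbitrarily small multiple of $\eta$ in the
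norm $\|\cdot\|_{\rho/2}$.

It remains to study the linear map that substitutes
\[
\psi_x(s)=a_x\psi'_{n(x)}(s/\La)+\text{error},
\]
where the error comes from $h(\om)-h(0)$. We show that it is bounded from radius
$\rho/2$ to radius $2\rho$, and that its norm is small after some local quadratic terms
are removed. Primes refer to the chain $D'$.

\emph{Step 2: two legs.} Let $n(x)<n(y)$ be $r\ge1$ new bonds apart. We claim
\begin{equation}\label{pair}
a_xa_y\,e^{d'(n(x),n(y))}\le C\La^{-1-(r-3)_+/2}\,e^{d(x,y)-|x-y|/2}.
\end{equation}
The left side equals $e\La^{-1}f_xf_y\prod_l(eM_l/\La)$, where $l$ runs over the $r-1$
inner nodes. These lie between $x$ and $y$. We always have $M_l\le C\La w_l$. If $l$ is
active and the next node is $k$ old bonds away, (S3) provides a site $l^*\equiv l$,
from $l$ up to that node, with $M_l\le Ckw_{l^*}$. Otherwise, and for the last inner
node, put $l^*=l$. By \eqref{ff}, $f_xf_y\prod w_{l^*}\le e^{d(x,y)-|x-y|}$.

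The last two inner nodes cost a constant. Any other active inner node costs
$Ck/\La\le\La^{-1/2}e^{k/4}$. Any other inner node in a spacer costs
$C\le\La^{-1/2}e^{k/4}$, where $k\ge\La^{3/2}$ is now the length of the following flank.
Each segment is used at most twice, and \eqref{pair} follows.

Write $\ell=(\log\La)^3$, and let $\lesssim$ ignore powers of $\log\La$. The same
computation gives the following refinement.
\begin{itemize}
\item[$(*)$] If $|x-y|\le\ell$ and $r\ge3$, the prefactor in \eqref{pair} is
$\lesssim\La^{-2}$, unless $r=3$ and the inner nodes form a spacer.
\end{itemize}

\emph{Step 3: trees.} Lengthen each new bond by $\frac15\log\La$, and let $\varphi$ be
the arc length coordinate on the new line so lengthened. By \eqref{pair},
\[
|\varphi(n(x))-\varphi(n(y))|\le\log(C/a_x)+\log(C/a_y)+d(x,y)-|x-y|/2 .
\]
Define a map $\pi$ from the old line to the new one by
\[
\varphi(\pi u)=\min_y\big\{\varphi(n(y))+\log(C/a_y)+d(u,y)-|u-y|/2\big\},
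\]
truncated at the ends. It is $1$-Lipschitz for the metric $d(u,u')-|u-u'|/2$, and
$|\varphi(\pi x)-\varphi(n(x))|\le\log(C/a_x)$.

Map an optimal old tree by $(u,s)\mapsto(\pi u,s/\La)$, and join each leg to its node.
The factor $a_x$ pays for this last connection up to a constant. An error leg
costs $C_\La\delta/\delta_0\le\La^{-10}$ in all, since $\pi j$ is within $C_\La$ of $j$ for
every node $j$.

Shortcuts need a separate argument. By Lemma~\ref{decay}(ii), a shortcut from $x$
to $y$ is used only if $y-x\ge K/C_\delta$. Replace it by the new shortcut between the
first and last nodes $i,j$ in $[x,y]$, joined to $\pi x$ and $\pi y$ along the line.
By the Schur determinant formula, $P'_{\om_0}(i,j)\le C_\delta P_{\om_0/\La}(i,j)$. So
Lemma~\ref{decay}(ii),(iii) shows that the length drops by at least
$3c_\delta(y-x)-C_\delta\ge2c_\delta(y-x)+20\log\La$, once $K$ is large.

Measure distances in the image also by
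\[
\min\big(1,\ \text{number of new bonds}+|s-s'|/\sqrt\La\big),
\]
with $s,s'$ the old times and fractions of bonds counted proportionally. Each edge
gains $\frac15\log\La$ times its length in this auxiliary metric. In addition, an old
edge gains half of $|s-s'|^{1/2}$, and half the number of sites it travels along the
line.

Choose a maximal $1$-separated set among the legs that are not error legs, say $m$
legs. The image tree has auxiliary length at least $(m-1)/2$. Each of the other
such legs is at the node of a chosen leg, at a new time distance at most
$\La^{-1/2}$. As in \cite{Ma}, we use
\begin{equation}\label{pauli}
\psi'_j(s)\psi'_j(s')=\psi'_j(s)\big(\psi'_j(s')-\psi'_j(s)\big)
\end{equation}
to gain $C\La^{-1/2}$ for that leg. A term of degree $n$ thus acquires the factor
$C^n\La^{-(n-1)/10}$.

Fixing a new leg instead of an old one costs $\La$ for the time and at most $C\La^2$
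for the site. So the map is bounded, and it is small on terms with $n\ge100$. It is
also small on terms of lower degree that have an error leg, or whose tree has a
shortcut or extends over more than $\ell$ in space or time, since these gain
$\La^{-10}$. A factor $\exp(-c_\delta\cdot\text{spatial extent})$ remains unused.

\emph{Step 4: the remaining terms.} For these the old tree has length at least the
$d$-diameter of the legs. The new tree has length at most $C$ plus the $d'$-distance
between the extreme nodes, which are $r$ bonds apart. If $r\ge1$ we apply
\eqref{pair} to two extreme legs. Each use of \eqref{pauli} now gains
$\lesssim\La^{-1}$. The total gain must beat the time factor $\La$ and the sum over
positions.

Let $n\ge4$, and suppose that all legs lie in one segment. They go to at most two
nodes, so \eqref{pair} and \eqref{pauli} give $\La^{-3}$. Two unused factors $a_x$ make
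the sum over positions $\lesssim1$, by Lemma~\ref{decimate}.

Let $n\ge4$, and suppose that the legs are within $\ell$ of a node. There are
$\lesssim1$ positions, and we need a gain $\La^{-2}$. If two legs go to the same node,
this comes from two uses of \eqref{pauli}, or from one use and \eqref{pair}.
Otherwise $r\ge3$, and $(*)$ applies. In its exceptional case there are two legs on
each side of the spacer. We then apply \eqref{pair} to each of the two pairs, the
bond of the spacer having bounded length.

For $n=2$ we use the parity of the kernel in time.
\begin{itemize}
\item $r=0$. The kernel is odd, so the term has norm at most
$C\eta\sum_{n(x)=j}a_x^2$. If this sum is below a small absolute constant, we leave
the term. Otherwise $z'_j\ge c$, and we remove the part linear in $\nu$. The rest is
$\lesssim\La^{-2}\eta$.
\item $r=1$. We remove the parts of order $\nu^0$ and $\nu^2$. The rest is
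$\lesssim\La\cdot\La^2\cdot\La^{-1}\cdot\La^{-4}\eta$.
\item $r=2$. There are $\lesssim1$ positions and the kernel is odd. The term is
$\lesssim\La\cdot\La^{-1}\cdot\La^{-1}\eta$.
\item $r\ge3$. By $(*)$ the term is $\lesssim\La^{-1}\eta$, except across a spacer with
$r=3$. There we remove the part of order $\nu^0$, and the rest is
$\lesssim\La^{-2}\eta$.
\end{itemize}
What is left has norm at most $\eta/4$ at radius $2\rho$.

\emph{Step 5: the removed terms.} Put them into the Gaussian measure. This replaces
$D'$ by $D'+\chi F$, where $F$ is a banded polynomial matrix with
$|F_{ij}|\le C_\delta\rho^{-2}\eta\,e^{-d'(i,j)}$. Its tridiagonal part changes $t',z',b'$ as
stated in the lemma.

For each spacer $(j,j+1)$ there is also a constant entry $F_{j-1,j+2}$, of size at
most $C_\La\delta\rho^{-2}\eta\,t'_{j-1}t'_{j+1}$. Cancel it by the substitution
\[
\psi_j\mapsto\psi_j-\frac{F_{j-1,j+2}}{t'_{j-1}}\,\psi_{j+2}.
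\]
At $\om=0$ and to first order, the only other effect is to multiply $t'_{j+1}$ by
$1+O(\eta)$. If $W$ is the matrix of these substitutions, we obtain
$W^T(D'+F)W=D''+G$. Here $D''$ is regular, by the margins in Lemma~\ref{decimate}.
The matrix $G$ is banded, and its weighted entries are at most
$\rho^{-2}(C_\La\delta\eta|\om|+C_\delta\eta^2)$.

Return $\chi G$ to the interaction. It contributes $\delta^{-1}G(\delta\nu)$, whose norm is
a small multiple of $\eta$. We are left with a state whose chain is $D''$ and whose
matrix is $E=G-W^TFW$. The spare radius absorbs the action of $W$ on the legs. The
gains of Step~3 absorb the change of $O(\eta)$ per bond in the metrics. So the size
is at most $\eta/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gap}]
Regard $X_k$ as a set of nodes in $[1,L]$, so that it has segments and ranges
there. Let $\mathcal N_x$ be the product of the factors $N_x$ up to level $k$. Let
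$\hat f$ be associated with the original couplings, including the corrections made
up to that level. By Lemma~\ref{decimate} and induction, the weights at level $k$
satisfy
\begin{equation}\label{mass}
w_x=\La^{-k}\mathcal N_x\hat f_x^2,\qquad
z_xw_x\asymp\La^{-k}\sum_{y\text{ in the range of }x}\hat f_y^2 .
\end{equation}
The constants are uniform, because step $k$ changes $z$, and the ratios of $\hat f$
within a range, by factors $1+O(\eta_k)$.

If $x<y$ lie in a segment $(i,j)$ of $X_k$, with $x\equiv j$ and $y\equiv i$, then
\begin{equation}\label{wrong}
\hat f_x\hat f_y\le C\La^k .
\end{equation}
Indeed, either they lie in the same way in one segment of $X_{k-1}$, and we go down
one level, or they belong to the ranges of two sites $x'<y'$ of $X_{k-1}\cap(i,j)$.
In the second case (S1) and \eqref{mass} apply.

On the other hand, by (S2) and \eqref{mass}, the ranges of two consecutive active
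sites of level $k\ge1$ contain points $x,y$ with
\begin{equation}\label{heavy}
\hat f_x\hat f_y\ge c\La^k/L .
\end{equation}
Thus the last level $k_*$ having an active site is at most $CL$. By (S4), the number
of spacer sites in $X_{k+1}$ is at most $|X_k|/\La$. So no site is left $\log L$ levels
after $k_*+1$.

\emph{The number of levels.} For $k\ge h$ the corrections still to come have total
size $O(L\eta_k)=O(1)$. So $\hat f_x\hat f_y\asymp\exp(U_y-U_x)$ for odd $x$ and even
$y$. Put $\bar n=\mathfrak n(h)+1$. By \eqref{heavy} there are at most $C\bar n$ active
sites at these levels. Hence $|X_{k_1}|\le C\bar n$ at $k_1=\lceil h+\log L\rceil+1$, and
at most $C\bar n$ later steps remove a site. Let $k_2=\max(k_*,k_1)$.

Applying \eqref{wrong} when no site is left gives $R\le k_2\log\La+C\log L$. For the
converse let $m=\lceil C\log L\rceil$. Either $k_2\le k_1+C\bar nm$, or there is a level
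$k\in[k_*-C\bar nm,k_*]$ with $X_k=X_{k-m}$. In the second case apply \eqref{heavy} to
the first two sites of $X_k$, with $x$ odd and $y$ even. If $y<x$, this contradicts
\eqref{wrong} at level $k-m$. So $x<y$ and $R\ge k\log\La-C\log L$. In both cases
\begin{equation}\label{levels}
|R-k_2\log\La|\le C(h+\bar n\log L).
\end{equation}

\emph{The last integration.} The skeleton chosen at level $k_2$ has only ghosts, so
the whole chain satisfies (S1). The nonzero entries of $D(0)^{-1}$ above the
diagonal are $\pm f_xf_y$, with $x$ odd and $y$ even. By \eqref{double},
$\|D(\om)^{-1}\|\le C$ for complex $|\om|\le2\delta$. We can therefore integrate all
remaining fields at once. We use Fact~\ref{SW} with time weights only and
$\alpha'\le CL$, which is allowed because $\eta_{k_2}\le L^{-10}$.

\emph{Upper bound.} Suppose that $k_2=k_*$, and let $x$ be active at this level. Then
$x$ was active at all earlier levels. So at frequencies $\delta\nu\La^{-k_2}$ with
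$|\nu|<1/2$, its field has only been rescaled. The two-point function of $H_L$ at
$\om=\frac14\delta\La^{-k_2}$ therefore satisfies
\[
|G_{xx}(\om)|=\La^{k_2}\mathcal N_x^{-1}\big(D(\delta/4)^{-1}_{xx}+O(L^{-1})\big)
\ge c\La^{k_2}\mathcal N_x^{-1},
\]
by Lemma~\ref{decay}(i). The spectral representation gives
$|G_{xx}(\om)|\le C\om/\Delta_L^2$. A step that removes no site has
$N_x=1+O(\eta_k)$, so $\log\mathcal N_x\le C(h+\bar n)$. Hence
\[
\log\Delta_L\le-k_2\log\La+C(h+\bar n).
\]
If $k_2=k_1$, the same inequality follows from $\Delta_L\le CL$.

\emph{Lower bound.} Let $O$ be a monomial in the $\gamma_x$, with its phase chosen to
make it self-adjoint. Add $\lambda_1O(0)+\lambda_2O(s)$ to the interaction, where the
$\lambda_i$ are nilpotent and have the parity of $O$. Measure the terms containing a
$\lambda_i$ by the same norm, but with no leg fixed, and with the tree required to
reach the time of that insertion. Initially these norms are at most $e^{CL}$. By
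Steps 1 and 3 above, each level multiplies them by at most a constant. The
coefficient of $\lambda_1\lambda_2$ thus satisfies
\[
|\langle O(s)O(0)\rangle-\langle O\rangle^2|\le\exp\big(CL-(\delta s\La^{-k_2})^{1/2}\big).
\]
The $2^L$ monomials form an orthogonal basis of the operators. Decay for all of
them forces the ground state to be unique. The sum of the left sides over $O$ is
then at least $e^{-s\Delta_L}$. Taking $s=CL^2\La^{k_2}$ gives
$\Delta_L\ge c\La^{-k_2}/L$. Together with \eqref{levels}, the two bounds prove the
lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{local}]
\emph{Step 1: definition of $\Phi$.} Take the Hamiltonian on $J=[x,y]$, and attach
two more Majorana operators at $x-1$ and $y+1$ by couplings $\epsilon=e^{-C_3|J|}$. They
do not enter the interaction. Let $G$ be the two-point function between these two
probes at zero frequency, and put $\Phi=\log(\epsilon^2|G|)$. This depends only on
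$t_x,\dots,t_{y-1}$.

Consider any run for this second system. If a probe is not a skeleton node, (S1)
forces the bond next to it to be at least $c/\La$. For large $C_3$ this does not
happen during the first $C|J|$ levels, by \eqref{mass}. By that time all other sites
have disappeared, by \eqref{heavy} and (S4). At the last level that contains the
probes, integrate their fields as in the previous proof. Since $f_{x-1}f_{y+1}\ge1$
there, \eqref{mass} gives $|G|=\hat f_{x-1}\hat f_{y+1}(1+O(g))$. So the renormalized
couplings $\tilde t$ of \emph{every} run of the second system satisfy
\begin{equation}\label{Phi}
\Phi=\sum_{x\le u<y}(-1)^{u-x}\log\tilde t_u+O(g).
\end{equation}
We construct such a run that follows the standard run on $[1,L]$ away from the
ends of $J$.

\emph{Step 2: extending a skeleton.} Suppose that two regular chains share an
interval, on which their weights agree within one percent. We claim that the second
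has a skeleton that coincides there with the standard skeleton of the first, except
within $C_\La$ sites of the ends. We may assume that the interval is long. We describe
the modification at the right end; the left end is treated in the same way.

Among the last $5\La^2$ common sites there are $p\le r$ such that one of the following
holds.
\begin{enumerate}
\item[(a)] The sites $p$ and $r+1$ are consecutive nodes.
\item[(b)] $r-p=\lceil\La^2\rceil$, there is no node in $[p-\La^2,r]$, and $p$ has the
parity of the preceding node.
\end{enumerate}
In the second chain, erase the weights of the sites of the parity of $p$ in $(p,r]$.
Give $p$ the weight $\bar m_p$ in case (a), and make it a ghost in case (b). Apply the
construction of Lemma~\ref{skeleton} from $p$ to the right ghost, with $\Theta$ replaced
by a large absolute multiple $\Theta'$ of it. We number the intervals $I_0,I_1,\dots$,
the first one counting the parity of $p$. Take as new nodes the heaviest sites of the
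cores, with two exceptions concerning $I_0$. In case (b) it receives no node. In case
(a) we keep $p$ if $m_0\le100\bar m_p$.

By \eqref{o1} and \eqref{o2}, the skeleton conditions hold to the right of the first
node for the modified weights. By (S1) for the first chain,
\begin{equation}\label{erased}
m_{p+1}((p,u])\cdot(\text{erased weight in }(u,r])\le C\Theta^2 .
\end{equation}
So restoring the erased weights adds at most $C\Theta^2$ in (S1). Let $j$ be the node
of $I_1$. If $j\le r$, then by \eqref{erased} and \eqref{o1} the erased weight to the
right of $j$ is at most $C(\Theta/\Theta')^2\min(m_0,m_2)$. This is negligible for (S2) and
for the second half of (S3).

Suppose that in case (a) the node $p$ is replaced by a later site $p'$. Splitting
$I_0$ into three intervals shows that, in the modified weights,
$m_p([p,u])\,m_{p+1}((u,p'))\le3\Theta'^2$ for $p\le u<p'$. This gives (S1) for the segment
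ending at $p'$. With $u=p$ and (S2), it also shows that the mass of the preceding node
grows by a bounded factor.

In case (b), \eqref{double} and the second inequality in \eqref{o2} force
$j\ge r-C\La$. By \eqref{double}, the weight of the parity of $j$ in the segment to the
left of $p$ is negligible compared with $m_1$. By \eqref{double} and \eqref{o2}, the
weight of the parity of $p$ in $(r,j)$ is negligible compared with $w_p$. So the old and
new pieces join into a segment satisfying (S1), and the masses at its two ends
hardly change.

All these bounds hold for any choice of the new nodes in their cores. The first half
of (S3) therefore follows as in Lemma~\ref{skeleton}. The constants obtained are
absolute, and this fixes $\kappa$. The inserted pairs are copied from the first chain
and completed greedily near the ends.

\emph{Step 3: comparison.} Choose the second run by Step 2, with the same $N_j$ at
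common spacers. The runs then share an interval $J_k$ of sites at level $k$, where
$J_0=J$. We take for $J_{k+1}$ the nodes that are more than $C_4$ sites from the ends of
$J_k$. Let $\operatorname{dist}(u)$ be the number of sites from $u$ to the ends of $J_k$.

We show by induction that the parameters $\log t,\log z,b,p,q,E$ of the two states
differ at $u$ by at most $C\eta_ke^{-c\operatorname{dist}(u)}$. At the same time we show
that the difference of the kernels with all legs in $J_k$ has norm at most $C\eta_k$,
when the weight is multiplied by $\exp(c\min_i\operatorname{dist}(\xi_i))$. The first
bound is summable in $u$, so it makes Step 2 applicable.

The length of a shortcut increases with the interval it spans. So optimal trees for
such legs stay in $J_k$, and their lengths in the two systems differ by a negligible
amount per edge. Terms with a leg outside $J_k$ have norm at most $\eta_k$, and we
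count them as differences located at distance $0$.

By the resolvent identity and the spare decay in Lemma~\ref{decay}(iii), the two
covariances $\Gamma$ differ on $J_k$ by $O(e^{-c\operatorname{dist}})$ in the weighted norm.
Interpolate linearly between the two interactions and between the two covariances,
and differentiate the tree expansion. Each term contains one of these differences
and at least one vertex. The factor left unused in Step 3 of the proof of
Lemma~\ref{step} carries the decay from that difference to the external legs. The new
parameters are Lipschitz functions of the old ones and of the removed terms, within
a bounded distance.

So one step multiplies the bounds by a constant, while passing to $J_{k+1}$ gains
$e^{-cC_4}$. For large $C_4$ the induction closes. The same argument applied to the
initial integration gives the case $k=0$.

At level $k$, each run has at most $C(k+1)$ sites in $J$ that lie outside $J_k$. The
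corrections on common bonds are recorded on the same original bonds in both runs.
Therefore
\[
\sum_{x\le u<y}|\log\hat t_u-\log\tilde t_u|\le C\sum_k(k+1)\eta_k\le C|g| .
\]
With \eqref{U} and \eqref{Phi}, this proves the lemma.
\end{proof}

\end{document}
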